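\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}

\numberwithin{equation}{section}

\begin{document}

\title[Partial regularity for the semigeostrophic equations]
{Global-in-time partial regularity for the semigeostrophic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this paper, we prove a partial regularity theorem for the semigeostrophic equations, which couple the second boundary-value problem of the Monge-Amp\`ere equation with a transport equation. In any bounded convex domain, and on the torus, every weak solution with a smooth, uniformly convex initial potential is at every time smooth outside a closed set of measure zero. Almost every fluid particle avoids this set for all time. The result holds in dimensions two and three, for data of any size. A main ingredient is that almost every trajectory of a Hamiltonian system with a convex, non-smooth Hamiltonian is met by no other trajectory.
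\end{abstract}

\maketitle

\baselineskip=16.4pt
\parskip=3pt

\section{Introduction}

This paper is concerned with the evolutionary second boundary-value problem
\begin{equation}\label{dual}
\left\{\begin{array}{ll}
\det D^2v_t=\rho_t &\quad\mbox{in }\R^n,\\[2pt]
\overline{\p v_t(\R^n)}=\overline\Om, &\\[2pt]
\p_t\rho+\dv(\rho U)=0, &\quad U=J(y-Dv_t(y)),
\end{array}\right.
\end{equation}
where $\Om\subset\R^n$ is a bounded convex domain, $v_t=v(t,\cdot)$ is convex with subdifferential $\p v_t$, and $J$ is an antisymmetric matrix with $\|J\|\le1$. We also consider the periodic problem, where the second line is replaced by the condition that $v_t-|y|^2/2$ is $\Z^n$-periodic. When $Jy=(-y_2,y_1)$ in $\R^2$, or $Jy=(-y_2,y_1,0)$ in $\R^3$, \eqref{dual} is the dual form of the semigeostrophic equations
\begin{equation}\label{SG}
\p_tDP+(D^2P)\,u=J(DP-x),\qquad \dv u=0\qquad\mbox{in }\Om,
\end{equation}
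a basic model of large-scale atmospheric flow and of weather fronts \cite{CP}. Here $u$ is the fluid velocity, and the modified pressure $P_t$ is the Legendre transform of $v_t$.

By a \emph{weak solution} we mean a continuous function $v$ on $[0,\infty)\times\R^n$, convex in $y$, which satisfies the first equation of \eqref{dual} in the sense of Alexandrov with a uniformly bounded density $\rho$, the boundary (or periodicity) condition, and the last equation in the sense of distributions. Global weak solutions go back to Benamou and Brenier \cite{BB}. They exist for every convex Lipschitz $P_0$ such that $\rho_0=(DP_0)_\#dx$ is bounded, see also \cite{ACDF1,ACDF2,L2}.

At a fixed time the regularity theory is well developed. If $\rho_t$ is positive on a convex domain and vanishes outside, global estimates were obtained by Caffarelli \cite{C96} and by Chen, Liu and Wang \cite{CLW2}. The latter authors proved in \cite{CLW1} the $C^{2,\alpha}$, $W^{2,p}$ and $W^{2,1+\epsilon}$ estimates in dimension two under weak assumptions on the boundaries. The sharp $C^{2,\alpha}$ and $W^{2,p}$ estimates in all dimensions are due to Collins and Tong \cite{CT} and to Chen, Li and Wang \cite{CLiW}. For non-convex open sets, the solution is regular outside a closed null set by Figalli and Kim \cite{FK}, see also \cite{DF2} and the recent study \cite{CLLLW} of the dimension of this set.

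Much less is known about the evolution, because the hypotheses of these theorems are not known to persist. Classical solutions were constructed for a short time by Loeper \cite{L2} on the torus and by Silini \cite{Si} in two-dimensional domains. Their global existence on the torus is a well-known open problem \cite{F2}, and in a bounded domain $DP$ is expected to develop discontinuities. For large times, the known regularity is that of the Monge-Amp\`ere equation with a \emph{measurable} right hand side, however smooth the datum is. Ambrosio, Colombo, De Philippis and Figalli \cite{ACDF1,ACDF2} obtained Sobolev regularity from the $W^{2,1}$ estimate \cite{DF}, and H\"older estimates for $\p_tv$ on the torus can be found in \cite{CGLWZ}. These results require $\rho_0$ to be positive everywhere. In the physical case of a bounded domain and a bounded $DP_0$, the density has compact support, and the a priori estimates only give $U\in BV$. A one-sided bound on $\rho$ does not imply $v\in W^{2,1}$ \cite{Mo}.

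We prove that the regularity of the datum is in fact propagated for all time, away from a closed set of measure zero. Our first result is for bounded domains.

\begin{theorem}\label{thm1}
Let $\Om\subset\R^n$, $n\ge2$, be a bounded convex domain, and let $v$ be a weak solution to \eqref{dual} with $P_0$ Lipschitz in $\Om$. Assume that $P_0\in C^{k+2,\alpha}_{loc}(\Om_0)$ and $D^2P_0>0$ in an open set $\Om_0\subset\Om$, for some integer $k\ge0$ and $\alpha\in(0,1)$. Then for every $T>0$ there are an open set $\Om_T\subset\Om_0$ with
\begin{equation}\label{full}
|\Om_0\setminus\Om_T|=0,
\end{equation}
and a locally Lipschitz map $X:[0,T]\times\Om_T\to\Om$ with $X_0(x)=x$, such that
\begin{itemize}
\item[$(i)$] each $X_t$ is a volume preserving $C^{k+1,\alpha}_{loc}$ diffeomorphism onto its image, and $\mathcal O_T=\{(t,X_t(x)):0\le t\le T,\ x\in\Om_T\}$ is relatively open in $[0,T]\times\Om$;
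\item[$(ii)$] $D^2P>0$ in $\mathcal O_T$ and, with $u_t=(\p_tX_t)\circ X_t^{-1}$, locally in $\mathcal O_T$ we have
\[
P\in L^\infty_tC^{k+2,\alpha}_x,\qquad \p_tDP,\ u\in L^\infty_tC^{k,\alpha}_x;
\]
\item[$(iii)$] $(P,u)$ solves \eqref{SG} in $\mathcal O_T$, the first equation almost everywhere and the second in the sense of distributions.
\end{itemize}
The sets $\Om_T$ decrease with $T$ and do not depend on $k,\alpha$, and $X$ does not depend on $T$.
\end{theorem}

In particular, let $P_0\in C^\infty(\overline\Om)$ be uniformly convex, and let $\Sigma$ be the complement in $[0,\infty)\times\Om$ of $\bigcup_T(\mathcal O_T\cap\{t<T\})$. Then $\Sigma$ is relatively closed, \emph{every} time slice of $\Sigma$ has measure zero, and $P$ and $u$ are $C^\infty$ in space outside $\Sigma$. Almost every particle never reaches $\Sigma$ or $\p\Om$. The map $X$ is the Lagrangian flow of Cullen and Feldman \cite{CF}, which was constructed as a measurable map. One may compare Theorem \ref{thm1} with the partial regularity for the Navier-Stokes equations \cite{CKN}, although \eqref{SG} has no dissipation. To our knowledge it is the first result of this kind for \eqref{SG}, in any dimension.

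\vspace{5pt}
In the periodic case we also bound the size of the exceptional set.

\begin{theorem}\label{thm2}
Let $v$ be a periodic weak solution with $P_0-|x|^2/2\in C^{k+2,\alpha}(\T^n)$ and $D^2P_0>0$. Then the conclusion of Theorem \ref{thm1} holds with $\Om=\Om_0=\T^n$. Moreover, for all $T>0$ and $0<r\le r_0$,
\begin{equation}\label{size}
\big|\{x\in\T^n:\dist(x,\T^n\setminus\Om_T)<r\}\big|\le C\Big(\frac{T}{|\log r|}\Big)^{1+\epsilon},
\end{equation}
where $\epsilon,r_0,C>0$ depend only on $n,\alpha$ and $P_0$.
\end{theorem}

Taking $r=r_0$ in \eqref{size} we see that $\Om_T=\T^n$ for small $T$. Thus the short time regularity in \cite{L2} holds for every weak solution. We do not decide whether $\Om_T=\T^n$ for all $T$.

\vspace{5pt}
Our third result overcomes the lack of Sobolev estimates near the vacuum $\{\rho=0\}$, and does not involve the Monge-Amp\`ere equation. Let $v\in C([0,T]\times\R^n)$ be convex in $y$, with
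\begin{equation}\label{growth}
|p|\le C(1+|y|)\qquad\mbox{for all }p\in\p v_t(y).
\end{equation}
A \emph{trajectory} is a Lipschitz curve $\gamma:[0,T]\to\R^n$ such that
\begin{equation}\label{incl}
\dot\gamma(t)\in J\big(\gamma(t)-\p v_t(\gamma(t))\big)\qquad\mbox{for a.e. }t.
\end{equation}
We call $\gamma$ \emph{isolated} if $\tilde\gamma(t)\ne\gamma(t)$ for all $t\in[0,T]$ and every trajectory $\tilde\gamma\neq\gamma$.

\begin{theorem}\label{thm3}
Let $v$ be as above and $U=J(y-Dv_t)$.
\begin{itemize}
\item[$(i)$] Let $\Gamma$ be a set of trajectories which is compact in $C([0,T];\R^n)$, and let $\Gamma_t=\{\gamma(t):\gamma\in\Gamma\}$. Then $|\Gamma_t|$ is independent of $t$. So is $\int_{\Gamma_t}\rho_t$, for every bounded solution of $\p_t\rho+\dv(\rho U)=0$ which is weakly continuous in time.
\item[$(ii)$] Almost every point of $\R^n$ is the initial point of an isolated trajectory.
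\end{itemize}
\end{theorem}

Ambrosio's theorem \cite{Am} gives uniqueness among flows with bounded compression. That is not enough here, as a null set of trajectories could carry the vacuum to a dense set. Almost everywhere uniqueness of individual trajectories holds for $W^{1,p}$ fields with bounded divergence when $p>n$ \cite{CC}, but fails for general divergence free $W^{1,p}$ fields when $p<n$ \cite{BCD}. Our proof applies the anisotropic argument of Bouchut \cite{Bo} and Ambrosio \cite{Am} to a distance function instead of a convolution. This is possible because the Hessian measure of a convex function controls the oscillation of its gradient in the sup norm.

Theorem \ref{thm3} shows that almost every particle is surrounded by fluid at all times. The interior $W^{2,1+\epsilon}$ estimate then makes the maximal function of $D^2v$ integrable along almost every trajectory, as in the work of Crippa and De Lellis \cite{CD}. The main point is that this integrability is an \emph{open} condition on the trajectory. We prove this by an iteration on scales, performed at all times simultaneously. A Lipschitz bound for $Dv$ down to one scale controls the oscillation of $\rho$ at that scale, and this gives the Lipschitz bound at the next one.

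\vspace{5pt}
In \S2 we collect the facts we need on convex functions and on trajectories. In \S3 we deduce Theorems \ref{thm1} and \ref{thm2} from Theorem \ref{thm3}, which is proved in \S4.

\section{Preliminary}

\subsection{Convex functions}

In \S2.1 and \S2.2, $v$ is a convex function on $\R^n$, and $\det D^2v=\rho$ is understood in the sense of Alexandrov. We use the comparison principle, Alexandrov's maximum principle and John's lemma, for which we refer to \cite{F1}. Constants $c_n,C_n>0$ depend only on $n$. Denote
\[
\omega_v(y,s)=\diam\p v(\overline B_s(y)),\qquad
S_h[v](y)=\{z:v(z)<v(y)+p\cdot(z-y)+h\},
\]
where $p$ is any element of $\p v(y)$.

\begin{lemma}\label{osc}
We have $\omega_v(y,s)\le C_ns^{1-n}\,\Delta v(B_{4s}(y))$, where $\Delta v$ is regarded as a measure.
\end{lemma}

\begin{proof}
We may assume $y=0$, $s=1$. Since $|D^2v|\le\Delta v$, the Poincar\'e inequality, applied twice, gives an affine function $\ell$ with $\|v-\ell\|_{L^1(B_4)}\le C_n\Delta v(B_4)$. The Lipschitz constant of the convex function $v-\ell$ in $B_2$ is at most $C_n\|v-\ell\|_{L^1(B_4)}$, see \cite[\S6.3]{EG}.
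\end{proof}

The following interior estimates are known, see also \cite[Chapters 3 and 4]{F1}.

\begin{lemma}\label{known}
Assume that $B_{1/M}(y)\subset S\subset B_M(y)$, where $S=S_h[v](y)$, and that $0<\lambda\le\rho\le\Lambda$ in $S$. Let $B=B_{1/(2M)}(y)$. There are $\beta,\epsilon>0$ depending only on $n,\lambda,\Lambda$, and $C$ depending also on $M$, such that
\begin{itemize}
\item[$(i)$] $S_{\tau h}[v](y)\subset B_{C\tau^\beta}(y)$ for $0<\tau\le1$, see \cite{C91};
\item[$(ii)$] $v\in W^{2,1+\epsilon}(B)$ and $\|D^2v\|_{L^{1+\epsilon}(B)}\le C$, see \cite{DFS,Sch};
\item[$(iii)$] $\|D^2v\|_{C^{k,\alpha}(B)}$ is bounded in terms of $n,\lambda,\Lambda,M,k,\alpha$ and $\|\rho\|_{C^{k,\alpha}(S)}$, see \cite{C90b}.
\end{itemize}
\end{lemma}

We also use the classical estimate of Pogorelov and Calabi. If $S$ is convex, $B_{1/2}\subset S\subset B_n$, and $\det D^2w=1$ in $S$ with $w$ constant on $\p S$, then the derivatives of $w$ of order one to four at a point of $S$ are bounded in terms of $n$ and the distance to $\p S$.

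The next lemma is Caffarelli's localisation argument \cite{C90a,C92}. We give the proof because our lower bound on $\rho$ is only local.

\begin{lemma}\label{strict}
Assume that $\rho\le\Lambda$ in $\R^n$ and $\rho\ge\lambda>0$ in a ball $B$ centred at $y$. Then every supporting affine function of $v$ at $y$ agrees with $v$ only at $y$.
\end{lemma}

\begin{proof}
Subtracting that function, assume $v\ge0=v(y)$. If an ellipsoid $E$ lies in $\{v<h\}\cap B$, comparison with a quadratic polynomial gives $|E|\le Ch^{n/2}$. By John's lemma and a dilation about $y$,
\begin{equation}\label{vol}
|\{v<h\}\cap B_R(y)|\le C_Rh^{n/2}\qquad\mbox{for all }h,R>0.
\end{equation}
The set $Z=\{v=0\}$ contains no line, since otherwise $\p v(\R^n)$ lies in a hyperplane. So $Z$ has an exposed point $z_0$. Suppose it contains another point $z_1$. Choose an affine $\ell$ with $\ell(z_0)=0$, $\ell(z_1)=-1$ and $\ell<0$ on $Z\setminus\{z_0\}$. Then $Z\cap\{\ell\ge-1\}$ is compact, and the closed convex sets $\{v\le h(\ell+1)\}$ decrease to it as $h\downarrow0$. Hence the sets $S^h=\{v<h(\ell+1)\}$ are uniformly bounded for small $h$, and $\delta_h:=\sup_{S^h}\ell\to0$. By \eqref{vol}, $|S^h|\le Ch^{n/2}$.

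The function $v-h(\ell+1)$ vanishes on $\p S^h$ and equals $-h$ at $z_0$. Since $z_0,z_1\in\overline{S^h}$, after normalising $S^h$ the distance from $z_0$ to the boundary is at most $C_n\delta_h$. Alexandrov's maximum principle gives
\[
h^n\le C_n\delta_h|S^h|\int_{S^h}\rho\le C\delta_hh^n,
\]
which is false for small $h$.
\end{proof}

\subsection{Flatness}

Let $r>0$ and let $A$ be a matrix with $\det A>0$. We say that $v$ is \emph{$\delta$-flat on $(y,r,A)$} if, for some affine function $\ell$,
\[
\Big|r^{-2}v(y+rAz)-\ell(z)-\tfrac12|z|^2\Big|\le\delta\qquad\mbox{for }|z|\le1.
\]
The Monge-Amp\`ere density of the rescaled function is $(\det A)^2\rho(y+rAz)$. The two lemmas below are a form of Caffarelli's perturbation argument \cite{C90b}, see also \cite{JW}. What matters for us is that the first one uses only finitely many scales.

\begin{lemma}\label{iter}
There are $\theta,\delta_*\in(0,1/8)$, depending only on $n$, with the following property. Let $v$ be $\delta_*$-flat on $(y,r,A)$, let $\sigma=\|A^{-1}\|^{-1}$, and
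\[
\eps_j=\big\|(\det A)^2\rho-1\big\|_{L^\infty(y+2\theta^jrAB_1)}.
\]
If $m\ge0$ and $\sum_{0\le j<m}\eps_j\le\delta_*$, then
\begin{equation}\label{lipscale}
\omega_v(y,s)\le C_n\sigma^{-2}s\qquad\mbox{for }\tfrac14\theta^mr\sigma\le s\le\tfrac14r\sigma.
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde v$ be convex, with $|\tilde v-|z|^2/2|\le\delta$ in $\overline B_1$ and $|\det D^2\tilde v-1|\le\eps$ in $B_1$. Assume $\delta,\eps\le\bar\delta$, a small dimensional constant. Then $S=\{\tilde v<1/4\}$ satisfies $B_{1/2}\subset S\subset B_1$. Let $w$ solve $\det D^2w=1$ in $S$, $w=1/4$ on $\p S$. Comparing $\tilde v-1/4$ with $(1\pm\eps)^{1/n}(w-1/4)$ we get $|\tilde v-w|\le C_n\eps$.

Since $\|w\|_{C^4(B_{1/3})}\le C_n$, the difference $w-|z|^2/2$ solves a homogeneous, uniformly elliptic linear equation with $C^2$ coefficients in $B_{1/3}$. Therefore
\[
\big\|w-|z|^2/2\big\|_{C^3(B_{1/4})}\le C_n(\delta+\eps).
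\]
Let $M=(D^2w(0))^{-1/2}$, so that $\det M=1$. By Taylor's formula, $\tilde v$ is $\big(C_n\theta(\delta+\eps)+C_n\theta^{-2}\eps\big)$-flat on $(0,\theta,M)$. Fixing $\theta$ small, we find $C_0=C_0(n)$ such that $\tilde v$ is $(\delta/2+C_0\eps)$-flat on $(0,\theta,M)$ and $\|M^{\pm1}\|\le e^{C_0(\delta+\eps)}$.

Put $\delta_0=\delta_*$ and $\delta_{j+1}=\delta_j/2+C_0\eps_j$. Then $\sum_{j\le m}\delta_j\le(2+2C_0)\delta_*$. Choose $\delta_*$ such that $(2+2C_0)\delta_*\le\bar\delta$ and $e^{C_0(3+2C_0)\delta_*}\le2$. By induction, for $j\le m$ the function $v$ is $\delta_j$-flat on $(y,\theta^jr,AM_j)$, where $\det M_j=1$ and $\|M_j^{\pm1}\|\le2$. The gradient of each rescaled function has oscillation at most $C_n$ on $\overline B_{1/2}$, by convexity. Hence $\omega_v(y,\frac14\theta^jr\sigma)\le C_n\theta^jr/\sigma$ for $j\le m$. As $\omega_v$ is monotone in $s$, \eqref{lipscale} follows.
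\end{proof}

\begin{lemma}\label{start}
There are $\eps_*,\tau\in(0,1)$, depending only on $n$, with the following property. Assume that $S=S_h[v](y_0)$ is bounded and $|\rho/\bar\rho-1|\le\eps_*$ in $S$, for a constant $\bar\rho>0$. Then for every $y\in y_0+\frac12(S-y_0)$ there are $r\ge\tau\sqrt h$ and $A$ with $(\det A)^2\bar\rho=1$, such that $v$ is $\delta_*$-flat on $(y,r,A)$ and $y+2rAB_1\subset S$.
\end{lemma}

\begin{proof}
Write $S=z_0+r_1A_1\tilde S$, where $\det A_1=\bar\rho^{-1/2}$ and $B_1\subset\tilde S\subset B_n$. Let $\tilde v$ be the function $r_1^{-2}v(z_0+r_1A_1\,\cdot)$ minus an affine function, such that $\tilde v=0$ on $\p\tilde S$. Let $w$ solve $\det D^2w=1$ in $\tilde S$, $w=0$ on $\p\tilde S$. By comparison, $|\tilde v-w|\le C_n\eps_*$, and $h/r_1^2=-\min\tilde v$ lies between $c_n$ and $C_n$.

By Alexandrov's maximum principle, the point corresponding to $y_0$ is at distance at least $c_n$ from $\p\tilde S$. By convexity the same holds for the point $\tilde y$ corresponding to $y$. So $w$ is bounded in $C^3(B_{c_n}(\tilde y))$. Let $A=A_1(D^2w(\tilde y))^{-1/2}$ and $r=\tau_1r_1$. For small $\tau_1$ we have $y+2rAB_1\subset S$, and $v$ is $C_n(\tau_1+\eps_*\tau_1^{-2})$-flat on $(y,r,A)$. It remains to choose $\tau_1$ and then $\eps_*$ small.
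\end{proof}

\subsection{Trajectories}

Let $v$ be as in Theorem \ref{thm3}. The set-valued map $(t,y)\mapsto J(y-\p v_t(y))$ has closed graph, non-empty compact convex values and linear growth. We use the following standard facts on such differential inclusions \cite[Chapter 2]{AC}.
\begin{itemize}
\item[$a$)] A trajectory passes through every point $(t,y)\in[0,T]\times\R^n$. Two trajectories which meet can be concatenated at the meeting time.
\item[$b$)] The trajectories whose graphs meet a given compact set form a compact subset of $C([0,T];\R^n)$, and are uniformly Lipschitz.
\item[$c$)] For every trajectory $\gamma$ and every $t$, all limit points of the quotients $\frac{\gamma(t')-\gamma(t)}{t'-t}$ as $t'\to t$ lie in $J(\gamma(t)-\p v_t(\gamma(t)))$.
\end{itemize}
For $E\subset\R^n$ we denote
\[
Y_{t,t'}(E)=\{\gamma(t'):\gamma\mbox{ is a trajectory and }\gamma(t)\in E\}.
\]
By $b$), this set is compact if $E$ is compact.

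\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

Fix $T>0$ and a weak solution $v$ as in Theorem \ref{thm1} or \ref{thm2}, with $\rho\le\Lambda$. Condition \eqref{growth} holds in both cases. In the periodic case $v_t-|y|^2/2$ is periodic and semiconvex, hence $C_n$-Lipschitz. The measures $\rho_t\,dy$ are weakly continuous in $t$ because $v$ is continuous.

Let $W=DP_0(\Om_0)$, with $W=\R^n$ in the periodic case. Since $P_0$ is convex and $D^2P_0>0$ in $\Om_0$, the set $W$ is open and $DP_0$ is a diffeomorphism onto $W$, with inverse $Dv_0$. Thus $\rho_0$ is positive and $C^{k,\alpha}_{loc}$ in $W$.

Let $G$ be the set of initial points of isolated trajectories, and for $a\in G$ let $t\mapsto Y_t(a)$ be the trajectory starting at $a$. By Theorem \ref{thm3}, $G$ has full measure, and for every compact set $E$,
\begin{equation}\label{transport}
|E|=|Y_{t,0}(E)|,\qquad \int_E\rho_t=\int_{Y_{t,0}(E)}\rho_0.
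\end{equation}
We record three consequences.
\begin{itemize}
\item[(T1)] $Y_t$ preserves the Lebesgue measure and pushes $\rho_0$ forward to $\rho_t$.
\item[(T2)] If $B$ is a closed ball and $\lambda_1\le\rho_0\le\lambda_2$ on $Y_{t,0}(B)$, then $\lambda_1\le\rho_t\le\lambda_2$ a.e. in $B$.
\item[(T3)] For $a\in G$ and $\delta>0$ there is $r>0$ such that every trajectory with $\min_t|\gamma(t)-Y_t(a)|\le r$ satisfies $\max_t|\gamma(t)-Y_t(a)|<\delta$.
\end{itemize}
Indeed, (T1) holds since $Y_t^{-1}(E)=G\cap Y_{t,0}(E)$, and (T2) follows by applying \eqref{transport} to the compact subsets of $B$. If (T3) failed, then by $b$) some other trajectory would meet $Y_t(a)$. Note that (T3) makes $Y$ continuous on $[0,T]\times G$.

\begin{lemma}\label{tube}
Let $a\in G\cap W$ and $y_t=Y_t(a)$. There are $\lambda,r>0$ such that $\rho_t\ge\lambda$ in $B_r(y_t)$ for all $t\in[0,T]$. Moreover, for every $d\in(0,1]$ there is $h>0$ such that
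\begin{equation}\label{sections}
B_{h/C_1}(y_t)\subset S_h[v_t](y_t)\subset B_d(y_t)\qquad\mbox{for all }t\in[0,T],
\end{equation}
where $C_1$ is any upper bound for $\sup_t\omega_{v_t}(y_t,1)$.
\end{lemma}

\begin{proof}
The first statement follows from (T2) and (T3). By Lemma \ref{strict}, the continuous function $v_t(z)-v_t(y_t)-p\cdot(z-y_t)$ is then positive on the compact set $\{(t,p,z):p\in\p v_t(y_t),\ |z-y_t|=d\}$. Any $h$ not exceeding its minimum gives the second inclusion. The same function is at most $C_1|z-y_t|$ for $|z-y_t|\le1$, which gives $h\le C_1d$ and the first inclusion.
\end{proof}

Define
\[
K(t,y)=1+\sup_{s>0}\frac{\omega_{v_t}(y,s)}{s},\qquad \kappa[\gamma]=\int_0^TK(t,\gamma(t))\,dt.
\]
The function $K$ is Borel, since $\omega_{v_t}(y,s)$ is upper semicontinuous in $(t,y)$ and the supremum can be taken over rational $s$. Any two trajectories satisfy $|\frac d{dt}(\tilde\gamma-\gamma)|\le K(t,\gamma)|\tilde\gamma-\gamma|$ at almost every time where $K(t,\gamma)<\infty$. So if $\kappa[\gamma]<\infty$, Gronwall's inequality gives
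\begin{equation}\label{gron}
|\tilde\gamma(t)-\gamma(t)|\le e^{\kappa[\gamma]}\,|\tilde\gamma(t')-\gamma(t')|\qquad\mbox{for all }t,t'\in[0,T]
\end{equation}
and every trajectory $\tilde\gamma$. In particular $\gamma$ is isolated. For $a\in G$ write $\kappa(a)=\kappa[Y_\cdot(a)]$, and set
\[
W_T=\{a\in G\cap W:\kappa(a)<\infty\}.
\]

\begin{lemma}\label{ae}
We have $|W\setminus W_T|=0$.
\end{lemma}

\begin{proof}
Let $a\in G\cap W$ and $y_t=Y_t(a)$. By Lemmas \ref{tube} and \ref{known}$(ii)$, there are $r,\epsilon>0$ such that $v_t$ is bounded in $W^{2,1+\epsilon}(B_{5r}(y_t))$, uniformly in $t$. Using Lemma \ref{osc} for $s\le r$ and \eqref{growth} for $s>r$, we obtain
\begin{equation}\label{max}
K(t,y)\le C+C\mathcal M\big(\chi_{B_{5r}(y_t)}\Delta v_t\big)(y)\qquad\mbox{for }y\in B_r(y_t),
\end{equation}
where $\mathcal M$ is the Hardy-Littlewood maximal operator. As $\mathcal M$ is bounded on $L^{1+\epsilon}$, we have $\int_{B_r(y_t)}K(t,y)\,dy\le C$. By (T3) there is a ball $B$ centred at $a$ with $Y_t(B\cap G)\subset B_r(y_t)$ for all $t$. By (T1) and Fubini's theorem, $\int_{B\cap G}\kappa\le CT$. Countably many such balls cover $G\cap W$, and the lemma follows.
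\end{proof}

The next lemma is the key step.

\begin{lemma}\label{open}
There is a constant $N=N(n)$ with the following property. For every $b\in W_T$ there is $r_b>0$ such that $B_{r_b}(b)\subset W_T$ and $\kappa\le N\kappa(b)$ in $B_{r_b}(b)$.
\end{lemma}

\begin{proof}
Write $y_t=Y_t(b)$, $K_t=K(t,y_t)$ and $\kappa=\kappa(b)$. Choose $R,H>0$ such that $\overline B_R(b)\subset W$ and
\[
|\rho_0(a')/\rho_0(a)-1|\le H|a-a'|^\alpha\qquad\mbox{for }a,a'\in\overline B_R(b).
\]
With the constants of Lemmas \ref{iter} and \ref{start}, fix $d_0>0$ such that
\begin{equation}\label{d0}
d_0\le\min\{1,R/2\},\qquad H(2d_0)^\alpha\le\eps_*,\qquad \frac{Hd_0^\alpha}{1-\theta^\alpha}\le\delta_*.
\end{equation}
Let $N\ge1$ be the dimensional constant in \eqref{key} below. Put $d=d_0e^{-N\kappa}$, take $h$ satisfying \eqref{sections} for this $d$, and let
\begin{equation}\label{rb}
r_b=\frac{\tau^2h}{2C_1}\,e^{-\kappa}.
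\end{equation}
Note that $r_b\le d$. Let $\gamma$ be any trajectory with $a:=\gamma(0)\in B_{r_b}(b)$. By \eqref{gron},
\begin{equation}\label{near}
|\gamma(t)-y_t|<\frac{\tau^2h}{2C_1}\qquad\mbox{for all }t.
\end{equation}
We show in three steps that $K(t,\gamma(t))\le NK_t$ for all $t$, which proves the lemma.

\vspace{3pt}
\noindent{\bf Step 1.}
We find a starting scale. By \eqref{gron}, the set $Y_{t,0}(\overline B_d(y_t))$ lies in $\overline B_{d_0}(b)$. By (T2) and \eqref{d0}, $|\rho_t/\rho_0(a)-1|\le\eps_*$ in $S_h[v_t](y_t)$. In view of \eqref{sections} and \eqref{near}, Lemma \ref{start} applies at the point $\gamma(t)$. So for each $t$ the function $v_t$ is $\delta_*$-flat on some $(\gamma(t),r_t,A_t)$, where
\begin{equation}\label{At}
r_t\ge\tau\sqrt h,\qquad(\det A_t)^2\rho_0(a)=1,\qquad\gamma(t)+2r_tA_tB_1\subset B_d(y_t).
\end{equation}
In particular $2r_t\|A_t\|\le d$. Let $\sigma_t=\|A_t^{-1}\|^{-1}$.

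\vspace{3pt}
\noindent{\bf Step 2.}
We bound $\sigma_t^{-2}$ by $K_t$. Take a unit vector $z$ with $|A_tz|=\sigma_t$, and let $\zeta=r_tA_tz$. By flatness and convexity,
\begin{equation}\label{second}
\tfrac12r_t^2\le v_t(\gamma(t)+\zeta)+v_t(\gamma(t)-\zeta)-2v_t(\gamma(t))\le r_t\sigma_t\,\omega_{v_t}(\gamma(t),r_t\sigma_t).
\end{equation}
The last factor is at most $C_1$ by \eqref{At}. Hence $r_t\sigma_t\ge\tau^2h/(2C_1)>|\gamma(t)-y_t|$, and therefore
\begin{equation}\label{outer}
\omega_{v_t}(\gamma(t),s)\le\omega_{v_t}(y_t,s+r_t\sigma_t)\le5K_ts\qquad\mbox{for }s\ge\tfrac14r_t\sigma_t.
\end{equation}
Inserting \eqref{outer} in \eqref{second}, we get
\begin{equation}\label{sigma}
\sigma_t^{-2}\le10K_t.
\end{equation}

\vspace{3pt}
\noindent{\bf Step 3.}
We \emph{claim} that for all $m\ge0$ and all $t\in[0,T]$,
\begin{equation}\label{claim}
|\rho_t/\rho_0(a)-1|\le H(\theta^md_0)^\alpha\qquad\mbox{a.e. in }B_{\theta^md}(\gamma(t)).
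\end{equation}
Suppose this holds for all indices $j<m$, which is no assumption when $m=0$. Since $\gamma(t)+2\theta^jr_tA_tB_1\subset B_{\theta^jd}(\gamma(t))$, by \eqref{d0} we can apply Lemma \ref{iter} to every $v_t$. Combine \eqref{lipscale}, \eqref{sigma} and \eqref{outer}, and note that $d\ge r_t\sigma_t$. We obtain
\begin{equation}\label{key}
s+\omega_{v_t}(\gamma(t),s)\le NK_t\,s\qquad\mbox{for all }s\ge\theta^md,\ t\in[0,T],
\end{equation}
where $N$ depends only on $n$.

For any trajectory $\tilde\gamma$, let $f(t)=\max\{|\tilde\gamma(t)-\gamma(t)|,\theta^md\}$. By \eqref{incl} and \eqref{key}, $|f'|\le NK_tf$ almost everywhere, so $f(0)\le e^{N\kappa}f(t)$. This means that
\[
Y_{t,0}\big(\overline B_{\theta^md}(\gamma(t))\big)\subset\overline B_{\theta^md_0}(a)\subset\overline B_R(b).
\]
Now (T2) gives \eqref{claim} for the index $m$, and the claim is proved. Thus \eqref{key} holds for every $m$. Letting $m\to\infty$ we get $K(t,\gamma(t))\le NK_t$.
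\end{proof}

For the regularity in time we need one global estimate. It is essentially due to Loeper \cite{L1}, and we give a direct proof. Let $x_t(a)=Dv_t(Y_t(a))$, which for each $t$ is defined for a.e. $a$. In the periodic case the integrals below are taken over $[0,1)^n$.

\begin{lemma}\label{time}
We have $\int|x_t-x_{t'}|\,\rho_0\,da\le C|t-t'|$ for $t,t'\in[0,T]$.
\end{lemma}

\begin{proof}
Denote the integral by $I$. In the case of a bounded domain $\rho_0$ has compact support, so the trajectories involved stay in a bounded set. In both cases their speed is bounded by a constant $V$. By (T1), $x_t$ and $x_{t'}$ both push $\rho_0$ forward to the Lebesgue measure on $\Om$, or on $\T^n$. The functions
\[
g=P_t(x_{t'})+v_t(Y_t)-x_{t'}\cdot Y_t,\qquad g'=P_{t'}(x_t)+v_{t'}(Y_{t'})-x_t\cdot Y_{t'}
\]
are non-negative, and
\[
g+g'=(x_t-x_{t'})\cdot(Y_t-Y_{t'})+(P_t-P_{t'})(x_{t'})-(P_t-P_{t'})(x_t).
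\]
The last two terms have the same integral, $P_t-P_{t'}$ being periodic in the periodic case. Hence $\int g\rho_0\le V|t-t'|\,I$.

Let $0<s\le1$, and let $z=Y_t+se$, where $e$ is a unit vector in the direction of $x_{t'}-x_t$. Since $P_t(x_{t'})\ge x_{t'}\cdot z-v_t(z)$, we have
\[
g\ge s|x_{t'}-x_t|-s\,\omega_{v_t}(Y_t,s).
\]
By Lemma \ref{osc}, Fubini's theorem and $\rho_t\le\Lambda$, we have $\int\omega_{v_t}(y,s)\rho_t(y)\,dy\le Cs$. Therefore $sI\le V|t-t'|\,I+Cs^2$. If $2V|t-t'|\le1$ we take $s=2V|t-t'|$. The general case follows by the triangle inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The argument applies equally to the periodic case. Define
\[
\Om_T=Dv_0(W_T),\qquad X_t=Dv_t\circ Y_t\circ DP_0.
\]
By Lemmas \ref{ae} and \ref{open}, $\Om_T$ is open and \eqref{full} holds. The last sentence of the theorem follows from these definitions. Fix $b\in W_T$ and $y_t=Y_t(b)$. By a \emph{tube} we mean a set $\{(t,y):0\le t\le T,\ |y-y_t|<r\}$. Its radius will be decreased finitely many times, and all bounds are uniform in $t$.

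\vspace{3pt}
\noindent{\bf Step 1.}
We prove the regularity in space. By Lemma \ref{open} and \eqref{gron}, the maps $Y_t$ are uniformly bi-Lipschitz on $B_{r_b}(b)$, and every trajectory meeting a sufficiently thin tube starts in $B_{r_b}(b)$. By (T2), in this tube $\rho_t=\rho_0\circ Y_t^{-1}$, which is bounded in $C^\alpha$ and bounded below. By Lemmas \ref{tube} and \ref{known}$(iii)$, $v_t$ is bounded in $C^{2,\alpha}$ in a tube. It is also uniformly convex there, because $\det D^2v_t$ is bounded below.

Suppose that $v_t$ is bounded in $C^{j+2,\alpha}$ in a tube, where $0\le j\le k$. Then $U$ is bounded in $C^{j+1,\alpha}$, and so are $Y_t$ near $b$ and $Y_t^{-1}$ in a tube. If $j<k$, then $\rho_t$ is bounded in $C^{j+1,\alpha}$, and Lemma \ref{known}$(iii)$ bounds $v_t$ in $C^{j+3,\alpha}$. By induction, $v_t$ is bounded in $C^{k+2,\alpha}$, $Y_t$ in $C^{k+1,\alpha}$, and $\rho_t$ in $C^{k,\alpha}$.

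\vspace{3pt}
\noindent{\bf Step 2.}
We prove the regularity in time. Fix $t_0\in[0,T]$ and a small ball $B=B_r(y_{t_0})$. For $t,t'$ close to $t_0$, the function $w=v_t-v_{t'}$ satisfies
\[
\dv(\mathcal A\,Dw)=\rho_t-\rho_{t'}=-\dv\int_{t'}^t\rho_sU_s\,ds\qquad\mbox{in }B,
\]
where $\mathcal A=\int_0^1\cof D^2(v_{t'}+sw)\,ds$. Here we used that the cofactor matrix of a Hessian is divergence free. By Step 1, $\mathcal A$ is uniformly elliptic and bounded in $C^{k,\alpha}$, and the integral on the right has $C^{k,\alpha}$ norm at most $C|t-t'|$.

For $y=Y_t(a)\in B$ we have $|Dw(y)|\le|x_t(a)-x_{t'}(a)|+C|t-t'|$, since $D^2v_{t'}$ is bounded. As $\rho_0$ is bounded below near $b$, Lemma \ref{time} gives $\|Dw\|_{L^1(B)}\le C|t-t'|$. The Poincar\'e inequality and the interior Schauder estimate for equations in divergence form now yield
\begin{equation}\label{liptime}
\|Dv_t-Dv_{t'}\|_{C^{k,\alpha}(B_{r/2}(y_{t_0}))}\le C|t-t'|.
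\end{equation}

\vspace{3pt}
\noindent{\bf Step 3.}
We return to the physical variables. The function $v_t$ is convex in $\R^n$, and $D^2v_t>0$ on the open set $Y_t(W_T)$. So $Dv_t$ maps this set diffeomorphically onto an open subset of $\overline\Om$, hence of $\Om$, and its inverse is $DP_t$.

By Steps 1 and 2, the maps $Y_t$ and $Dv_t$ are locally bounded in $C^{k+1,\alpha}$ together with their inverses, and are Lipschitz in $t$ with values in $C^{k,\alpha}$. These properties are preserved under composition and inversion, so they hold for $DP_t$ and $X_t$. This proves $(ii)$. It also shows that $\mathcal O_T$ contains a tube around each curve $t\mapsto X_t(x)$, so $\mathcal O_T$ is relatively open. Since $\det DY_t=1$ and $\rho_t\circ Y_t=\rho_0$, we have $\det DX_t=1$. This proves $(i)$, and that $\dv u=0$. Finally we differentiate in $t$ the identity
\[
DP_t(X_t(x))=Y_t(DP_0(x)).
\]
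The chain rule is valid almost everywhere because $(t,x)\mapsto(t,X_t(x))$ is locally bi-Lipschitz. By \eqref{incl} we get the first equation of \eqref{SG}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
It remains to prove \eqref{size}. The constants in this proof are independent of $T$. By (T2), $\min\rho_0\le\rho_t\le\max\rho_0$. Since $v_t-|y|^2/2$ is $C_n$-Lipschitz, we have $B_{c_n}(y)\subset S_1[v_t](y)\subset B_{C_n}(y)$ for all $t,y$. So Lemma \ref{known} applies everywhere with uniform constants. As in \eqref{max} we get $\|K(t,\cdot)\|_{L^{1+\epsilon}(\T^n)}\le C$. By (T1) and Minkowski's inequality,
\begin{equation}\label{kappa}
\|\kappa\|_{L^{1+\epsilon}(\T^n)}\le CT.
\end{equation}
In the proof of Lemma \ref{open}, the constants $C_1$ and $d_0$ can now be chosen independently of $b$ and $T$. By Lemma \ref{known}$(i)$ we may take $h=c\,d^{1/\beta}$. Then \eqref{rb} gives
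\[
\dist(b,\R^n\setminus W_T)\ge r_b\ge c\,e^{-C\kappa(b)}\qquad\mbox{for }b\in W_T.
\]
Hence, for small $r$, almost every $b$ within distance $r$ of $\R^n\setminus W_T$ satisfies $\kappa(b)\ge c|\log r|$. By \eqref{kappa} and Chebyshev's inequality, these points have measure at most $C(T/|\log r|)^{1+\epsilon}$ in $\T^n$. As $DP_0$ is a $C^1$ diffeomorphism of $\T^n$, \eqref{size} follows.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

In this section we use only Lemma \ref{osc} and the facts $a$)--$c$) of \S2.3. Since $J$ is antisymmetric, $\dv U=0$ in the sense of distributions. So $\rho\equiv1$ solves the continuity equation, and in part $(i)$ it suffices to consider $\int_{\Gamma_t}\rho_t$. We may assume that $|\rho|\le1$ and $\Gamma\ne\emptyset$. Let
\[
\mathcal G=\{A\in GL(n,\R):AJA^{\top}=J\}.
\]

\begin{lemma}\label{group}
For every $\xi\in\R^n$ we have $\inf_{A\in\mathcal G}|A^\top\xi|=0$.
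\end{lemma}

\begin{proof}
In a suitable orthonormal basis, $J$ is block diagonal with $2\times2$ antisymmetric blocks and a zero block. So $\mathcal G$ contains every block diagonal matrix whose $2\times2$ blocks have determinant one and whose last block is invertible. The transposes of such matrices shrink each component of $\xi$ as much as we wish.
\end{proof}

Fix $A\in\mathcal G$, and define the Lipschitz function
\[
d(t,y)=\min_{\gamma\in\Gamma}\big|A^{-1}(y-\gamma(t))\big|.
\]
Let $\mu^A_t$ be the non-negative measure $\tr(A^\top D^2v_tA)$. By \eqref{growth}, it is bounded on compact sets uniformly in $t$. For $\delta>0$, let $\eta_\delta$ be the characteristic function of the ellipsoid $AB_{8\delta}$ divided by its volume.

\begin{lemma}\label{distance}
At almost every point where $0<d<2\delta$ we have
\begin{equation}\label{HJ}
|\p_td+U\cdot Dd|\le\delta\,\big(C_A+C_n\,\mu_t^A*\eta_\delta\big),
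\end{equation}
where $C_A$ depends on $A$, but $C_n$ does not.
\end{lemma}

\begin{proof}
Let $(t,y)$, $0<t<T$, be such a point at which $d$ is differentiable and $Dv_t(y)$ exists. Choose $\gamma\in\Gamma$ attaining the minimum, and let $z=\gamma(t)$. Then $d(t',y')\le|A^{-1}(y'-\gamma(t'))|$, with equality at $(t,y)$. Hence $Dd=A^{-\top}e$ for a unit vector $e$, and
\[
d(t',y)-d(t,y)\le-Dd\cdot(\gamma(t')-\gamma(t))+o(|t'-t|).
\]
Let $t'\downarrow t$ and $t'\uparrow t$. By $c$), there are $p^\pm\in\p v_t(z)$ such that
\[
-Dd\cdot J(z-p^-)\le\p_td\le-Dd\cdot J(z-p^+).
\]
Since $A^{-1}J=JA^\top$, it follows that
\[
|\p_td+U\cdot Dd|\le|A^{-1}J(y-z)|+\max_\pm\big|A^\top(Dv_t(y)-p^\pm)\big|.
\]
The first term is at most $2\delta\|A^{-1}JA\|$. The second is at most $\omega_{\tilde v}(A^{-1}y,2\delta)$, where $\tilde v=v_t\circ A$. By Lemma \ref{osc} this is bounded by
\[
C_n\delta^{1-n}\Delta\tilde v\big(B_{8\delta}(A^{-1}y)\big)
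=C_n\delta^{1-n}\,\frac{\mu_t^A(y+AB_{8\delta})}{|\det A|},
\]
and \eqref{HJ} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\chi$ be the characteristic function of the compact set $\{(t,y):y\in\Gamma_t\}=\{d=0\}$. It does not depend on $A$, and neither does the distribution
\[
\mathfrak m=\p_t(\rho\chi)+\dv(\rho\chi U)\qquad\mbox{in }(0,T)\times\R^n.
\]

\vspace{3pt}
\noindent{\bf Step 1.}
We estimate $\mathfrak m$. Let $\chi_\delta=\min\{1,(2-d/\delta)_+\}$. This function is Lipschitz with bounded support, and $\chi_\delta\to\chi$ at every point as $\delta\to0$. By the equation for $\rho$,
\[
\p_t(\rho\chi_\delta)+\dv(\rho\chi_\delta U)=\rho\,(\p_t\chi_\delta+U\cdot D\chi_\delta)=:f_\delta.
\]
By Lemma \ref{distance},
\begin{equation}\label{fdelta}
|f_\delta|\le\big(C_A+C_n\,\mu_t^A*\eta_\delta\big)\,\chi_{\{\delta<d<2\delta\}}\qquad\mbox{a.e.}
\end{equation}
In particular $\int|f_\delta|\,dy\le C$, uniformly in $t$ and $\delta\le1$. The functions $t\mapsto\int\rho_t\chi_\delta\,dy$ are continuous, hence uniformly Lipschitz on $[0,T]$. So their pointwise limit $t\mapsto\int_{\Gamma_t}\rho_t$ is Lipschitz on $[0,T]$.

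Split $\mu_t^A$ into its absolutely continuous and singular parts. For each $t$, the convolution of the first with $\eta_\delta$ converges in $L^1_{loc}$, while $\chi_{\{\delta<d<2\delta\}}\to0$ pointwise. So this part and the constant $C_A$ contribute nothing to the limit of \eqref{fdelta}. Let $D^2_sv_t$ be the singular part of $D^2v_t$. By dominated convergence in $t$, for every test function $\varphi$,
\begin{equation}\label{defect}
|\langle\mathfrak m,\varphi\rangle|\le C_n\int_0^T\!\!\int_{\R^n}|\varphi|\;d\big(\tr(A^\top D_s^2v_tA)\big)\,dt.
\end{equation}

\vspace{3pt}
\noindent{\bf Step 2.}
We show that $\mathfrak m=0$. Alberti's rank-one theorem \cite{Al} says that the singular part of the derivative of a $BV$ map has a density of rank one with respect to its total variation. We apply it to each $Dv_t$, whose derivative is symmetric and non-negative. It follows that
\[
D_s^2v_t\,dt=(\xi\otimes\xi)\,\nu,\qquad\nu=\tr(D_s^2v_t)\,dt,
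\]
for a unit vector field $\xi(t,y)$. By \eqref{defect}, $\mathfrak m=g\,\nu$ for a function $g$ which satisfies, for each $A\in\mathcal G$,
\[
|g|\le C_n|A^\top\xi|^2\qquad\nu\mbox{-a.e.}
\]
Let $A$ run through a countable dense subset of $\mathcal G$. By Lemma \ref{group}, $g=0$ $\nu$-almost everywhere. So $\mathfrak m=0$, and the Lipschitz function $\int_{\Gamma_t}\rho_t$ is constant. This proves $(i)$.

\vspace{3pt}
\noindent{\bf Step 3.}
We prove $(ii)$. By $(i)$ and $b$), $|Y_{t,t'}(E)|=|E|$ for every compact set $E$ and all $t,t'\in[0,T]$. Let $B,B'$ be disjoint closed balls. Applying this to $B$, $B'$ and $B\cup B'$, we see that the compact set
\[
N_{t,t'}(B,B')=Y_{t,t'}(B)\cap Y_{t,t'}(B')
\]
has measure zero. Hence so does $Y_{T,0}(N_{0,T}(B,B'))$. Let $\mathcal N$ be the union of the sets $N_{t,0}(B,B')$ and $Y_{T,0}(N_{0,T}(B,B'))$, over rational $t\in[0,T]$ and disjoint balls with rational centres and radii. Then $|\mathcal N|=0$.

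Let $\gamma$ be a trajectory with $\gamma(0)=a\notin\mathcal N$, and suppose that another trajectory $\tilde\gamma$ meets it. If $\tilde\gamma(0)=a$, the two differ at a rational time $t$, and $a$ lies in some $N_{t,0}(B,B')$. If $\tilde\gamma(0)\ne a$, concatenation gives a trajectory from $\tilde\gamma(0)$ to $\gamma(T)$. Then $\gamma(T)$ lies in some $N_{0,T}(B,B')$, and $a\in Y_{T,0}(N_{0,T}(B,B'))$. Both cases contradict $a\notin\mathcal N$. So $\gamma$ is isolated.
\end{proof}

\begin{remark}
Theorem \ref{thm3} also shows that a patch cannot mix with the vacuum in finite time. Let $\rho_0$ be a multiple of $\chi_E$, where $E$ is bounded and open with $|\p E|=0$. The set $E_t=\R^n\setminus Y_{0,t}(\R^n\setminus E)$ is open, and by {\rm(T1)} $\rho_t$ is the same multiple of $\chi_{E_t}$. Moreover $|\p E_t|=0$, since $E_t$ lies in the compact set $Y_{0,t}(\overline E)$, whose measure is $|E|=|E_t|$. The convexity of $\Om$ plays no role here.
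\end{remark}

\end{document}
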